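\documentclass[10pt, reqno]{article}
\usepackage{amsmath,amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Oscillatory asymptotics of nonlinear cosmological perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linear perturbation theory indicates that the isotropic big bang of the
standard cosmological models is unstable. This paper determines what the
instability leads to for the full Einstein-Euler equations on $T^3$ with
$p=w\epsilon$ and $0\le w<1$. No symmetry is assumed and the fluid may be
tilted and rotating. It is shown that for almost every small analytic
perturbation of the flat model the singularity is of the oscillatory type
proposed by Belinskii, Khalatnikov and Lifshitz, outside a set of spatial
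points whose measure tends to zero with the amplitude. The curvature is
unbounded, particle horizons form, the matter becomes negligible and there are
infinitely many Kasner epochs, which follow a typical orbit of the Kasner map.
The first of these epochs is determined by the leading coefficient in the
asymptotic expansion of the linearized solution.
\end{abstract}

\section{Introduction}

The usual picture of the early universe is taken from the
Friedmann-Lemaitre-Robertson-Walker (FLRW) solutions of the Einstein-Euler
system. These begin with a singularity at which the density diverges, the
expansion is the same in all directions and the Weyl tensor vanishes. Since the
real universe is only approximately homogeneous and isotropic, it is necessary
to ask how much of this picture survives a small change in the initial data.

At the linear level the answer is known. For a spatially flat background with
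equation of state $p=w\epsilon$, scalar perturbations are described by a
potential which satisfies
\begin{equation}\label{basic}
\partial_\eta^2\Phi+\frac{2\nu+1}{\eta}\partial_\eta\Phi=w\Delta\Phi,
\qquad 2\nu=\frac{5+3w}{1+3w},
\end{equation}
where $\eta$ is conformal time. Allen and Rendall \cite{allen} obtained full
expansions of the solutions as $\eta\to0$. The leading term is
$\Phi_{-2\nu,0}(x)\eta^{-2\nu}$ and its coefficient can be prescribed freely.
Thus a general perturbation, however small, becomes large near the singularity,
and from then on the linearization says nothing about it. The subject of this
paper is what happens next.

A heuristic answer is part of the proposal of Belinskii, Khalatnikov and
Lifshitz (BKL) \cite{bkl70,bkl82}; see \cite{uggla} for a modern formulation.
According to this proposal different spatial points decouple near a generic
singularity and a fluid with $w<1$ ceases to influence the geometry. At each
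point the solution should pass through infinitely many epochs, separated by
short bounces. In each epoch it is close to a vacuum Kasner solution, with
exponents
\begin{equation}\label{kasner}
p(u)=\frac{(-u,\,1+u,\,u+u^2)}{1+u+u^2},\qquad u\ge1 .
\end{equation}
A bounce replaces $u$ by $f(u)$, where the Kasner map $f$ is given by
$f(u)=u-1$ for $u\ge2$ and $f(u)=1/(u-1)$ for $1<u<2$. The numbers of epochs
between successive inversions are the partial quotients of the continued
fraction of $u$, and so the dynamics is chaotic.

For homogeneous spacetimes a great deal of this has been proved; see
\cite{ringstrom,liebscher,reiterer,brehm,beguin}. Most theorems without
symmetry concern situations where there are no oscillations. These include
isotropic singularities \cite{anguige}, a restricted class of vacuum solutions
\cite{luk}, and scalar fields or stiff fluids \cite{andersson,rs,frs}. In
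particular the FLRW big bang with $w=1$ is stable in the sense of \cite{rs}.
For $w<1$ the velocity of the fluid can approach that of light. This has been
analysed on fixed Kasner-like backgrounds by Beyer \cite{beyer} and numerically
in the oscillatory case in \cite{fluids}. Li \cite{li} proved the occurrence of
a bounce in Gowdy spacetimes, and bounces in that class are counted in
\cite{counting}. The closest work is the very recent preprint \cite{proof},
which treats infinitely many gravitational bounces in inhomogeneous spacetimes.
I have seen only extracts of it, and no priority is claimed here for the
existence of inhomogeneous oscillatory solutions as such. To my knowledge there
is no previous theorem describing the singularity of a generic perturbation of
an FLRW solution for any $w<1$.

Such a theorem is proved here for all $0\le w<1$, including dust and radiation.
The data are not prepared so as to be close to a Kasner or Mixmaster solution.
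They are the FLRW data plus $\lambda d$, where the amplitude $\lambda$ is small
and the analytic perturbation $d$ may be, for instance, a typical sample of a
Gaussian random field. The conclusion is that the BKL picture holds on a set of
spatial points, and along a set of fluid world lines, of almost full measure.
Analyticity is used in an essential way. Nothing is asserted about the small
exceptional set, which is where spikes \cite{weaver} are to be expected.

The equations and two lemmas are collected in Sect.~\ref{prelim}. In
Sect.~\ref{departure} it is shown that the solution leaves the background along
a Bianchi I solution at each point, with shear given by linear theory
(Theorem \ref{thmdeparture}). In Sect.~\ref{approach} it is followed to the
singularity on a tree of shrinking cubes (Theorem \ref{thmapproach}). Bad cubes
are removed at each stage, in the spirit of the parameter exclusion of
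\cite{benedicks}. The argument needs no bound on the Lorentz factor of the
fluid and no lower bound on the quantities which trigger the bounces. This is
why it applies to general perturbations, but it leaves open the possibility
that the bounces stop. In Sect.~\ref{generic} that is excluded for almost all
data (Theorem \ref{thmgeneric}). The results are combined in
Theorem \ref{thmmain}.

\section{Preliminaries}\label{prelim}

The constant $w\in[0,1)$ is fixed. Units are chosen so that the Einstein tensor
equals the energy-momentum tensor, and Lebesgue measure on
$T^3=({\bf R}/2\pi{\bf Z})^3$ is normalized to be one. The metric is written as
$-\alpha^2ds^2+\gamma$, where $s$ increases \emph{towards the past} and
satisfies the wave equation. The last condition says that
$\alpha/\sqrt{\det\gamma}$ does not depend on $s$. A prime denotes
$\partial_s$, and the curves of constant $x$ are called timelines.

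Let $n$ be the future unit normal of the slices and $k$ their second
fundamental form, positive in the case of expansion. Let $e_a$ be an
orthonormal frame on the slices which is Fermi propagated along the timelines.
Define
\[
X_a=\alpha e_a,\quad K_{ab}=\alpha k(e_a,e_b),\quad \kappa=\tr K,\quad
L=\kappa I-K,\quad B_a=X_a(\log\alpha),
\]
and define a symmetric matrix $N$ with trace $y$ and a vector $A$ by
\[
[X_a,X_b]=\varepsilon_{abd}N_{dc}X_c+A_aX_b-A_bX_a .
\]
The matrix of coordinate components of the $X_a$ is denoted by $X$. The
coordinate speed of a causal curve is at most $|X|$. The four-velocity is
$z^{-1/2}(n+v_ae_a)$ with $z=1-v\cdot v$. With
$\Omega=e^q=(1+w)\alpha^2\epsilon/z$ and $\tilde w=w/(1+w)$, the energy
density, current and stress relative to $n$, multiplied by $\alpha^2$, are
\[
E=\Omega(1-\tilde wz),\qquad j=\Omega v,\qquad S=\Omega(v\otimes v+\tilde wzI).
\]

The standard orthonormal frame equations (cf.\ \cite{uggla}) take the following
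form. A star denotes a bilinear expression with constant coefficients,
$\partial$ stands for spatial coordinate derivatives and $\adj N$ is the matrix
of cofactors.
\begin{align}
X'&=-LX,\qquad (\log\alpha)'=-\kappa,\label{eqX}\\
A'&=-LA+X*\partial K,\qquad B'=-LB+X*\partial K,\label{eqA}\\
N'&=-KN-NK+X*\partial K,\label{eqN}\\
K'&=yN-\tfrac12y^2I+2\adj N-S+\tfrac12(\tr S-E)I\nonumber\\
&\qquad+(A,B)*(N,A,B)+X*\partial(N,A,B),\label{eqK}\\
E'&=\tr(KS)-\kappa E+(A,B)*j+X*\partial j,\label{eqE}\\
j'&=-Lj+N*S+(A,B)*(E,S)+X*\partial S.\label{eqj}
\end{align}
The first three terms in \eqref{eqK} are the Ricci tensor of a Bianchi class A
metric, rewritten using the Cayley-Hamilton theorem. Up to a sign, the term
$N*S$ is $\Omega v\times Nv$. The constraints are
\begin{align}
\kappa^2-\tr K^2-\tfrac12y^2&=2E-2\tr\adj N+(A,B)*(N,A,B)+X*\partial(A,B),
\label{ham}\\
\varepsilon_{abc}(KN)_{bc}&=\pm j_a+((A,B)*K+X*\partial K)_a .\label{mom}
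\end{align}
Equation \eqref{eqN} implies that
\begin{equation}\label{eqadj}
(\adj N)'=-L\adj N-(\adj N)L+N*(X*\partial K).
\end{equation}

Since $j/E=(1+w)v/(1+wv\cdot v)$ and $w<1$, the map $(v,q)\mapsto(E,j)$ has
invertible derivative on the \emph{closed} ball $|v|\le1$. Solving \eqref{eqE}
and \eqref{eqj} gives
\begin{equation}\label{eqv}
v'=-Lv+\chi v\pm v\times Nv+\ldots,\quad q'=-\chi+\ldots,\quad
\chi=(1-w)\frac{v\cdot Lv+\kappa z}{1-wv\cdot v}.
\end{equation}
The omitted terms are linear in $A$, $B$ and $X*\partial(v,q)$, with
coefficients which are holomorphic functions of $v$ near that ball. Thus $X$
and $V=(K,N,A,B,v,q)$ satisfy a closed system
\begin{equation}\label{system}
X'=-LX,\qquad V'=F(V)+H(v)(X*\partial V),
\end{equation}
which remains regular when the fluid moves at the speed of light. It is
invariant under the rescaling in which $s$ is divided by a constant, $X$, $K$,
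$N$, $A$, $B$ are multiplied by that constant, and $\Omega$ by its square.

Analytic data satisfying the constraints have a local analytic development in
this gauge, by the Cauchy-Kovalevskaya theorem. If the corresponding solution
of \eqref{system} is continued analytically then the constraints and the
definitions of $N$, $A$ and $B$ persist, since they are analytic identities.
The same is true of the identity
\begin{equation}\label{eqz}
(\tfrac12-\tilde w)(\partial_s-v_aX_a)z=z\cdot(\text{an analytic function}),
\end{equation}
which is obtained by contracting the Euler equation for the acceleration with
$n$. Hence $z$ stays positive along the fluid world lines. It therefore
suffices to continue solutions of \eqref{system}.

The background is the flat FLRW solution with conformal time
$\eta=\eta_0s^{-\beta}$, where $\beta=(1+3w)/(3-3w)$. For it $N$, $A$, $B$ and
$v$ vanish and
\[
K=\frac{\kappa}{3}I,\qquad\kappa=\frac{2}{(1-w)s},\qquad
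\Omega=\frac{1+w}{3}\kappa^2,\qquad X=\beta\eta_0s^{-1-\beta}I .
\]
Data are given at $s=1$. Throughout, $\eta_0$ is fixed and smaller than a
constant depending only on $w$. This means that the initial horizon is small
compared with the torus. The fields $(X,\log\alpha,K)$ will be called the free
fields. They determine $N$, $A$ and $B$ by differentiation and then the fluid
variables by \eqref{ham} and \eqref{mom}. Near the background they are subject
to no restriction, and they parametrize all data together with a choice of
lapse and frame.

For a Fourier series put $\|Z\|_r=\sum|Z_l|e^{r|l|}$, and for a Taylor series
about a given point put $\|Z\|_r=\sum|Z_l|r^{|l|}$. In both cases
$|l|=\sum|l_i|$. These norms are submultiplicative. They dominate the supremum
norm on the complex strip or polydisc of size $r$ and are controlled by the
supremum norm on one twice as large. Let ${\cal D}$ be the Banach space of real
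perturbations of the free fields on $T^3$ with $\|d\|_1<\infty$. For small
$d\in{\cal D}$ the solution with data $d$ means that whose free fields at $s=1$
are those of the background plus $d$. By a \emph{Gaussian measure} we mean a
centred Gaussian measure on ${\cal D}$ for which the real Fourier coefficients
are independent and have positive variances.

The following is a form of Ovsyannikov's version of the Cauchy-Kovalevskaya
theorem. It holds for both kinds of norm.

\begin{lemma}\label{ck}
Consider $\partial_tZ=MZ+\Psi(t,x,Z)+\Gamma^i(t,x,Z)\partial_iZ$, where $\Psi$
and $\Gamma^i$ are holomorphic in $(x,Z)$ and $M$ is a constant matrix with
$|e^{tM}|\le e^{mt}$ for $t\ge0$. Let $r(t)>0$ and suppose that
$\|Z\|_{r(t)}\le R$ implies
\[
\|\Psi\|_{r(t)}\le\varphi(\|Z\|_{r(t)}),\qquad
\|\Gamma^i\|_{r(t)}\le-\dot r(t),
\]
with $\varphi$ Lipschitz. Let $\dot\zeta=m\zeta+\varphi(\zeta)$ and
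$\zeta(0)\ge\|Z(0)\|_{r(0)}$. As long as $\zeta<R$ there is a unique solution,
and $\|Z(t)\|_{r(t)}\le\zeta(t)$. It depends holomorphically on $Z(0)$.
\end{lemma}

\begin{proof}
Truncation of a series does not increase its norm. Truncate the equation at a
finite order and solve the resulting ODE. Since
$\sum_i\|\partial_iZ\|_r=\partial_r\|Z\|_r$, the upper derivative of
$\|Z(t)\|_{r(t)}$ is at most
\[
m\|Z\|_r+\varphi(\|Z\|_r)+(\dot r+\max_i\|\Gamma^i\|_r)\partial_r\|Z\|_r .
\]
The last term is not positive, so the truncated solutions are bounded by
$\zeta$. By the theorems of Montel and Arzel\`a-Ascoli a subsequence converges
to a solution. The same estimate, applied locally to a difference, gives
uniqueness. Hence the whole sequence converges and the limit inherits the
holomorphic dependence.
\end{proof}

The next lemma is an elementary relative of Cartan's estimate. It says that
near most points an analytic function has small \emph{relative} variation,
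whatever its size.

\begin{lemma}\label{cartan}
Let $Q\subset{\bf R}^3$ be a unit cube and let $h$ be holomorphic with
$|h|\le1$ on the concentric polydisc of radius $100$. For $\rho\ge2$ and all
$x\in Q$ outside a set of measure $C\rho^{-3}$,
\[
|h(x+\xi)-h(x)|\le C\rho^8|\xi|\,(|h(x)|+e^{-\rho})\qquad
\text{for }\xi\in{\bf C}^3,\ |\xi|\le\rho^{-8}.
\]
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $h$ of degree $D=\lceil\rho\rceil$. On the
unit polydisc $h-P$ and its gradient are $O(e^{-\rho})$. Let $R\ne0$ be a
polynomial of degree at most $D$. On almost every line parallel to the $i$th
axis, $|\partial_iR/R|$ is at most $D$ divided by the distance to the nearest
complex zero. Hence $|\partial_iR|\le\rho^8|R|$ outside a set of measure
$2D^2\rho^{-8}$. Apply this to all non-zero derivatives of $P$, of which there
are at most $(D+1)^3$. Outside a set of measure $C\rho^{-3}$ it follows that
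$|\partial^lP(x)|\le\rho^{8|l|}|P(x)|$ for all $l$. Taylor's formula completes
the proof.
\end{proof}

\section{Departure from the background}\label{departure}

In this section the solution with data $\lambda d$ is followed up to times of
order $\lambda^{-1}$. The trace-free part of a matrix is denoted by a circle.

\begin{theorem}\label{thmdeparture}
Let $d\in{\cal D}$. For the linearized solution with data $d$ the perturbation
of $K^\circ$ converges as $s\to\infty$ to an analytic function $\Sigma(x)$,
which depends linearly and continuously on $d$. Put
$\sigma=(\frac32\tr\Sigma^2)^{1/2}$. Each real point where $\Sigma\ne0$ is the
centre of a polydisc with the following property. For any compact interval
$J\subset(0,\infty)$ and small $\lambda>0$ the solution with data $\lambda d$
is holomorphic on the polydisc for $1\le s\le\lambda^{-1}\max J$. As
$\lambda\to0$, uniformly there for $\lambda s\in J$,
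\begin{equation}\label{bianchi1}
\frac K\lambda\to\Sigma+\frac\sigma3\coth\vartheta\,I,\quad
\frac{\Omega}{\lambda^2}\to\frac{(1+w)\sigma^2}{3\sinh^2\vartheta},\quad
\frac{(X,N,A,B)}{\lambda}\to0,\quad v\to0,
\end{equation}
where $\vartheta=\frac12(1-w)\sigma\lambda s$.
\end{theorem}

\begin{proof}
Using \eqref{ham} and $\tr S=3wE+O(\Omega|v|^2)$, replace the trace of
\eqref{eqK} by
\begin{equation}\label{riccati}
\kappa'=-\tfrac12(1-w)\left(\kappa^2-\tfrac32\tr(K^\circ)^2\right)+{\cal R}.
\end{equation}
Here ${\cal R}$ consists of terms quadratic in $(N,A,B)$, a multiple of
$\Omega v\cdot v$ and terms $X*\partial(N,A,B)$. The right hand side of the
equation for $K^\circ$ consists of terms of the same kinds, with $v\otimes v$
in place of $v\cdot v$. Let $Y=(sN,sA,sB,v)$, and let $Z$ be the difference
between
\[
\left(s\kappa,\ q,\ (\beta\eta_0)^{-1}s^{1+\beta}X,\ sK^\circ,\ Y\right)
\]
and its background value. With $t=\log s$ the equations become
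\[
\partial_tZ=MZ+\Psi(Z)+\beta\eta_0s^{-\beta}\Gamma^i(Z)\partial_iZ .
\]
The coefficients $M$, $\Psi$ and $\Gamma^i$ depend only on $w$, and $\Psi$
vanishes to second order at zero. The matrix $M$ is block triangular. Its
eigenvalues are $-1$ for $s\kappa$, zero for $q$ and $X$, one for $sK^\circ$,
$-\beta$ for $(sN,sA,sB)$ and $1-\beta$ for $v$. The components of $sK^\circ$
are left eigenvectors, so the largest eigenvalue is semisimple and
$|e^{tM}|\le e^t$ in a suitable norm.

Apply Lemma \ref{ck} for Fourier series with $\varphi(\zeta)=C\zeta^2$ and
$r(0)=\frac12$. The total decrease in $r$ which is needed is $C(w)\eta_0$, and
this is less than $\frac14$. It follows that there are constants $c$ and $C$,
depending on $d$, such that
\begin{equation}\label{linearphase}
\|Z\|_{1/4}\le C\lambda s\qquad\text{for }1\le s\le c/\lambda .
\end{equation}
On the strip of width $\frac18$ the same bound holds for $\partial Z$. The
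undifferentiated terms in the equation for $Y$ vanish when $Y=0$, and so
\[
\partial_tY=(M_Y+O(\lambda s))Y+O(\lambda s^{1-\beta}),
\]
where the eigenvalues of $M_Y$ are at most $1-\beta$. Since
$\int\lambda s\,dt\le c$, Gronwall's inequality gives
$|Y|\le C\lambda s^{1-\beta/2}$. Consequently
\begin{equation}\label{shear}
|(K^\circ)'|+|{\cal R}|\le Cs^{-2}(|Y|^2+s^{-\beta}|\partial Z|)
\le C\lambda s^{-1-\beta}.
\end{equation}
Dividing by $\lambda$ and letting $\lambda\to0$ at fixed $s$ gives the same
integrable bound for the linearized solution, uniformly for bounded $d$. This
proves the statements about $\Sigma$. Comparing the two solutions at a large
fixed time and using \eqref{shear} afterwards shows that
$K^\circ/\lambda\to\Sigma$ when $\lambda s$ lies in a compact subset of $(0,c]$.
The last two limits in \eqref{bianchi1} follow there from the bounds for $Y$
and $Z$.

By \eqref{riccati} and \eqref{shear} any subsequential limit of
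$\kappa/\lambda$, as a function of $\lambda s$, solves
$\kappa'=-\frac12(1-w)(\kappa^2-\sigma^2)$. By \eqref{linearphase} it is
unbounded at zero. Hence it equals $\sigma\coth\vartheta$. The limit of
$\Omega$ is then given by \eqref{ham}.

To pass beyond $\lambda s=c$, rescale by $\lambda^{-1}$ and take a polydisc on
which $\sigma$ is holomorphic with positive real part. The limit in
\eqref{bianchi1} is a solution of \eqref{system} with $X=0$ on this polydisc
for all times. Subtract it and apply Lemma \ref{ck} for Taylor series on a
smaller polydisc. Now $\Psi$ and $\Gamma^i$ are both $O(\|Z\|)$ and the initial
value of $Z$ tends to zero. This gives the result on any bounded interval.
\end{proof}

The limit in \eqref{bianchi1} is the well-known Bianchi I solution with a fluid
\cite{jacobs}. For large $\vartheta$ it approaches the Kasner solution whose
exponents are the eigenvalues of $\frac13I+\Sigma/\sigma$. Let $u_0(x)$ be its
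parameter in \eqref{kasner}. Then $\det\Sigma/\sigma^3=p_1p_2p_3+\frac2{27}$,
and the modulus of this quantity is maximal exactly when two exponents agree.

Call $d$ \emph{non-degenerate} if $(\det\Sigma)^2$ is not a constant multiple
of $\sigma^6$. By analyticity the gradient of their ratio is then non-zero on
an open set of full measure. On that set $u_0$ is analytic, $1<u_0<\infty$ and
$\nabla u_0\ne0$.

For a scalar perturbation $\Sigma$ can be expressed by means of \eqref{basic}.
The linearized electric part of the Weyl tensor is gauge invariant. Multiply it
by $\alpha^2$. The Gauss equation shows that the result is
$\frac13\kappa\Sigma+O(s^{-1-\beta})$. In the conformal-Newtonian gauge it is
$(\beta\eta_0)^2s^{-2-2\beta}(\partial_i\partial_j\Phi)^\circ$. Since
$2\nu\beta=1+2\beta$, it follows that
\begin{equation}\label{hessian}
\Sigma=\text{const}\cdot(\partial_i\partial_j\Phi_{-2\nu,0})^\circ
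\end{equation}
with a non-zero constant. By Theorem 2 of \cite{allen} we may take
$\Phi_{-2\nu,0}=\cos x^1+\cos x^2$, which gives a non-degenerate trigonometric
polynomial $d_1$. For suitable points $x$ and $\tilde x$ the expression
$(\det\Sigma(x))^2\sigma(\tilde x)^6-(\det\Sigma(\tilde x))^2\sigma(x)^6$ is a
homogeneous polynomial on ${\cal D}$ which does not vanish at $d_1$. Thus the
degenerate perturbations form a closed set which meets each line parallel to
$d_1$ in finitely many points. It is nowhere dense and null for every Gaussian
measure.

\section{Asymptotics in the approach to the singularity}\label{approach}

\begin{theorem}\label{thmapproach}
Let $d\in{\cal D}$ be non-degenerate and let $\delta>0$. For all sufficiently
small $\lambda>0$ there are a compact set $G\subset T^3$ of measure greater
than $1-\delta$, a function $u_*:G\to(1,\infty)$ with $|u_*-u_0|<\delta$, and
constants $s_0$ and $\tau_0>1/\delta$ with the following properties. For
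$x\in G$ the timeline $[1,\infty)\times\{x\}$ lies in the maximal globally
hyperbolic development of the data $\lambda d$ and has finite length. Put
$\tau=\tau_0+\int_{s_0}^s\kappa$, so that the volume element is proportional to
$e^{-\tau}$. Then $\tau\to\infty$ and the following hold for $s\ge s_0$.
\begin{enumerate}
\item[(i)] The energy density relative to $n$ is at most
$\exp(-\tau^{4/5})(\tr k)^2$. The causal future of $[s,\infty)\times\{x\}$
meets the slice at time $s$ in a set of coordinate diameter at most
$\exp(-\tau^{4/5})$.
\item[(ii)] There is a finite or infinite sequence of bounce times
$\tau_1<\tau_2<\ldots$ with $\tau_{i+1}-\tau_i\ge\tau_i^{9/10}$. Suppose that
exactly $i$ of them precede $\tau$ and that none is within $\tau^{1/2}$ of it.
Then the eigenvalues of $k/\tr k$ differ from $p(f^i(u_*(x)))$ by at most
$\exp(-\tau^{1/3})$, and the Kretschmann scalar is at least a positive constant
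times $e^{3\tau}$.
\item[(iii)] The preimage under $u_*$ of a null set is a null set.
\item[(iv)] For any compact $G'\subset G$, the fluid world lines on which
$s\to\infty$ and $x$ tends to a point of $G'$ cover a subset of the initial
hypersurface of measure at least $(1-\delta)|G'|$. On these lines
$\epsilon\to\infty$, and $k/\tr k$ differs from its value on the limiting
timeline by at most $\exp(-\tau^{4/5})$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. The model for the dynamics is the
system
\begin{equation}\label{model}
K'=yN-\tfrac12y^2I,\qquad N'=-KN-NK
\end{equation}
on the invariant set ${\cal B}$ of real pairs $(K,N)$ with $\kappa>0$, $KN=NK$,
$\adj N=0$ and $\kappa^2-\tr K^2=\frac12y^2$. Denote the eigenvalues of $L$ by
$\mu_1\le\mu_2\le\mu_3$. The points of ${\cal B}$ with $N=0$ are the Kasner
equilibria, where
\begin{equation}\label{mus}
(\mu_1,\mu_2,\mu_3)=\kappa\,\frac{(1,u^2,(1+u)^2)}{1+u+u^2}.
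\end{equation}
Accordingly we define $u=(\mu_2/\mu_1)^{1/2}$ whenever $\mu_1>0$.

At the other points of ${\cal B}$ we have $N=y\,e\otimes e$, where $e$ is a
unit eigenvector of $K$, with eigenvalue $k_e$ say. Then $L'=-y^2e\otimes e$.
Hence $e$ and the two eigenvalues $\mu$, $\tilde\mu$ of $L$ on $e^\perp$ are
constant, and $\omega^2:=\mu\tilde\mu=k_e^2+\frac14y^2$. The solution is that
of Taub,
\begin{equation}\label{taub}
k_e=\omega\tanh2\omega(s-s_*),\qquad |y|=\frac{2\omega}{\cosh2\omega(s-s_*)} .
\end{equation}
The third eigenvalue of $L$ decreases from $(\sqrt\mu+\sqrt{\tilde\mu})^2$ to
$(\sqrt\mu-\sqrt{\tilde\mu})^2$. Thus the solution joins Kasner points with
parameters $u$ and $f(u)$. The trace $\kappa=\mu+\tilde\mu-k_e$ decreases by a
factor of at most three.

The construction uses a large parameter $\rho\ge\rho_0$, called the clock. Put
$\ell=\log\rho$. Constants $c$ and $C$ may depend on $w$, $d$ and $\delta$ but
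not on $\rho_0$ or $\lambda$. First $\rho_0$ is taken large and then $\lambda$
small. A \emph{node} consists of a closed real cube $Q$, a time $s$ and a value
of $\rho$. Let $r$ be the side of $Q$, let $\kappa_Q$ be the value of $\kappa$
at its centre and let $P(Q)$ be the concentric polydisc of radius $100r$. The
node is \emph{admissible} if the following hold at time $s$.
\begin{enumerate}
\item[(N1)] The solution is holomorphic on $P(Q)$, and there
$(K/\kappa_Q,N/\kappa_Q,v,q)$ differs from its value at the centre by at most
$1/\rho$. On $Q$ we have $z>0$.
\item[(N2)] On $P(Q)$ we have $|X|\le e^{-3\rho}$ and
$|A|,|B|,|\Omega|\le e^{-2\rho}$. On $Q$ we have $|\adj N|\le e^{-2\rho}$.
\item[(N3)] $r\ge\exp(-\rho^{4/5})$ and $\exp(-\rho^{4/5})\le\kappa_Q\le C$.
\item[(N4)] At points of $Q$ where $|N|\le\kappa/\rho$ the eigenvalues of $K$
are at least $\kappa\ell^{-4}$ apart.
\end{enumerate}
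By the constraints and Cauchy's inequality the equations defining ${\cal B}$
then hold on $Q$ with errors at most $\kappa^2e^{-\rho}$. Since
$\tr N^2=y^2-2\tr\adj N$, this implies that $(K,N)/\kappa$ is bounded. The
\L ojasiewicz inequality says that on a compact semialgebraic set the distance
to the zero set of a polynomial map is bounded by a constant times a positive
power of its modulus \cite[\S2.6]{bcr}. Hence
\begin{equation}\label{near}
{\rm dist}\left((K,N)/\kappa,{\cal B}\right)\le e^{-c\rho}.
\end{equation}

The next lemma advances the solution by one \emph{step}. In general the
velocity of the fluid can depend exponentially sensitively on position. The
main point is that away from the bounces this can be avoided by discarding a
small set.

\begin{lemma}\label{step}
Let $(Q,s_1,\rho)$ be admissible and put $T=\rho^{1/4}$. There are finitely
many closed subcubes $Q'$, at mutual distances at least $\exp(-2\rho^{4/5})$,
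which cover all but a fraction $C\rho^{-2}$ of $Q$ and have the following
properties.
\begin{enumerate}
\item[(a)] At time $s_1$,
$|N(x)-N(\tilde x)|\le\rho^{-1}(|N(x)|+\kappa_Qe^{-\rho})$ for
$x,\tilde x\in Q'$.
\item[(b)] The side $r'$ of $Q'$ is at least $e^{-CT}r$. Either
$r'\ge\rho^{-13}r$, or $|N|\ge\frac12\kappa_Q\exp(-\rho^{1/3})$ on $Q'$ at time
$s_1$.
\item[(c)] For $s_1\le s\le s_1+T/\kappa_Q$ the solution extends
holomorphically to the double of $P(Q')$, which is contained in $P(Q)$. There
$|K|,|N|,|A|,|B|\le C\kappa_Q$ and ${\rm Re}\,\kappa\ge\kappa_Q/4$. At each
time the quantities in (N1) differ from their values at the centre of $Q'$ by
at most $\rho^{-2}$, and $v$ is within $\rho^{-2}$ of the real unit ball.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\kappa_Q=1$ and put $t=s-s_1$. Apply Lemma \ref{cartan} to $z$
and the entries of $N$. If $|N|\le\kappa/\rho$ somewhere on $Q$ then, by (N1)
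and (N4), $K$ has a bounded holomorphic orthonormal eigenframe on $P(Q)$. In
that case apply the lemma also to the components $v_a$ in this frame. Divide
$Q$ into cubes of side about $\rho^{-12}r$ and keep those containing a point
$x_1$ outside all the exceptional sets. Within a complex distance
$10^4\rho^{-12}r$ of $x_1$ each function $h$ just listed satisfies
\begin{equation}\label{relative}
|h(x)-h(x_1)|\le C\rho^{-4}(|h(x_1)|+e^{-\rho}).
\end{equation}
This implies (a). We now choose a comparison function $\bar V$ with
$\bar A=\bar B=0$.

Suppose first that $|N(x_1)|\le\exp(-\rho^{1/3})$. Then the cube is not divided
further. Let $\bar N=0$ and $\bar K=K(s_1,x)$. Let $(\bar v,\bar q)$ solve
$v'=-Lv+\chi v$, $q'=-\chi$ for this matrix, with the actual initial values.
Differentiation shows that in the eigenframe the solution is
$\bar v_a=v_ae^{-\mu_at-\psi}$, $\bar q=q+\psi$, where $\psi(t,x)$ is
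determined by
\begin{equation}\label{implicit}
\sum_av_a^2e^{-2\mu_at-2\psi}+ze^{-2\kappa t-2\psi/(1-w)}=1 .
\end{equation}
Here unbarred quantities are evaluated at $s_1$. At $x_1$ the four terms are
non-negative and $|\psi|\le CT$. The derivative of the left hand side with
respect to $\psi$ lies between $-2/(1-w)$ and $-2$ there. Replace $x_1$ by a
complex point as in \eqref{relative}, keeping $\psi$ fixed. The eigenvalues
change by $O(\rho^{-11})$. By \eqref{relative} each term in \eqref{implicit},
and each $\bar v_a$, changes by at most
$C\rho^{-4}(1+e^{-\rho+CT})$. By the implicit function theorem
$(\bar v,\bar q)$ is holomorphic at these points for $0\le t\le T$ and differs
from its value at $x_1$ by $O(\rho^{-4})$. At $x_1$ the vector $\bar v$ lies in
the real unit ball.

Suppose next that $|N(x_1)|>\exp(-\rho^{1/3})$. Divide the cube further by a
factor of about $e^{C_1T}$, with $C_1$ to be chosen. On each piece let
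$(\bar K,\bar N)$ be a solution of \eqref{model} in ${\cal B}$, independent of
$x$, which starts within $Ce^{-c\rho}$ of the value at the centre. This exists
by \eqref{near}. Let $(\bar v,\bar q)$ solve \eqref{eqv} without the omitted
terms, starting from the value at the centre. This flow preserves the unit
ball, since under it $z'=2z(\chi/(1-w)-\kappa)$.

In both cases $(\bar K,\bar N,\bar v)$ stays within $O(\rho^{-4})$ of a fixed
compact real set, $|\bar\Omega|\le e^{-3\rho/2}$, and $\bar V'=F(\bar V)$ up to
terms proportional to $\bar\Omega$. Rescale the coordinates so that the cube
has side one and put $Z=(X,V-\bar V)$. By (N1)--(N3) and \eqref{relative},
initially $\|Z\|_{1000}\le e^{-C_1T}$. The equation for $Z$ has the form in
Lemma \ref{ck} with $M=0$,
\[
\|\Psi\|\le C_0\|Z\|+e^{-\rho},\qquad \|\Gamma^i\|\le C_0\|Z\|,
\]
for small $\|Z\|$, where $C_0$ does not depend on $C_1$. Take $C_1=C_0+2$ and
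$R=e^{-T}$. The loss of radius is at most $C_0Te^{-T}$, and so
$\|Z\|_{999}\le e^{-T}$ for $t\le T$. This proves (c). Finally shrink each cube
about its centre by the factor $1-\rho^{-2}$. This creates the required gaps,
and (b) holds by construction.
\end{proof}

During a step let the clock run according to $\rho'=\frac1{10}(1-w)\mu_1$, with
$\mu_1$ evaluated at the centre of $Q'$. The end of the step is then a new
node. By (c) and Cauchy's inequality $|\partial V|\le C/r'$ on $P(Q')$. Hence
\eqref{eqX}, \eqref{eqA}, \eqref{eqadj} and \eqref{eqv} show that the bounds
(N2) can deteriorate by at most a factor $e^{CT}$. It follows that throughout
the step, at the points of $Q'$, \eqref{near} holds and
\begin{equation}\label{approx}
K'=yN-\tfrac12y^2I+O(\kappa^2e^{-\rho}),\qquad
N'=-KN-NK+O(\kappa^2e^{-\rho}).
\end{equation}

The first nodes come from Theorem \ref{thmdeparture}. Choose finitely many
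disjoint closed cubes $Q_*$ of total measure greater than $1-\delta/2$. Each is
to lie inside one of the polydiscs of that theorem, and on each $1<u_0<\infty$
and some partial derivative of $u_0$ is nowhere zero. Let
$s_0=C\rho_0/\lambda$, with $C$ so large that the limit of $\Omega/\lambda^2$
in \eqref{bianchi1} is less than $e^{-3\rho_0}$ near these cubes. From now on
the variables are rescaled by $\lambda^{-1}$. Divide each $Q_*$ into cubes of
side about $\rho_0^{-3}$ and shrink these by the factor $1-\rho_0^{-2}$. In the
limit \eqref{bianchi1} the gradients of $K$ and $q$ are $O(\rho_0)$. Thus for
small $\lambda$ these cubes give admissible nodes with clock $\rho_0$, on which
$|N|\le e^{-\rho_0}$. Moreover $u(s_0,\cdot)$ is as close as desired to $u_0$
in $C^1(Q_*)$.

Repeated application of Lemma \ref{step} produces a tree of nodes. Each branch
is divided into \emph{rounds} as follows. Call a step \emph{quiet} if at its
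beginning $|N|\le\kappa\exp(-\rho^{9/10})$ at the centre of $Q'$. If the first
step of a round is quiet then it makes up the whole round. Otherwise the round
is called a \emph{transition}, and it ends at the first node where the elapsed
time exceeds $c_1\rho/\kappa_Q$. Here $\rho$ and $\kappa_Q$ refer to the
beginning of the round and $c_1$ is a small constant. A node at which a round
is due to begin is \emph{discarded}, and has no successors, if
\begin{equation}\label{discard}
{\rm dist}(u,{\bf Z})<\ell^{-3}\qquad\text{at the centre of its cube.}
\end{equation}

\begin{lemma}\label{rounds}
All nodes of the tree are admissible, and $\mu_1\ge c\ell^{-6}\kappa$ along its
branches. When a round is due to begin,
\begin{equation}\label{roundstart}
|N|\le\kappa\exp(-\tfrac12\rho^{9/10}),\qquad 1+c\ell^{-3}\le u\le2\ell^3
\end{equation}
on the cube. In a round the clock at most doubles. At each point of the final
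cube the final value of $u$ is within $\exp(-\frac13\rho^{9/10})$ of its
initial value if the round is quiet, and of the image of that value under $f$
if it is a transition. At most $C\ell$ transitions with $u<2$ occur before the
clock reaches $\rho$.
\end{lemma}

\begin{proof}
The proof is by induction on the number of steps. Thus \eqref{near} and
\eqref{approx} may be used up to the end of the current step. Consider the
round containing this step, beginning at a time $s_1$, and a point $x$ of the
current cube. By \eqref{roundstart} and \eqref{ham}, $K(s_1,x)$ is very close
to a Kasner point. The node was not discarded and $u$ varies by at most
$\ell^C/\rho$ on its cube, so ${\rm dist}(u,{\bf Z})\ge0.9\ell^{-3}$ at $x$.
Hence both $u$ and $f(u)$ lie in $[1+0.8\ell^{-3},2\ell^3]$, and
$f(u)\le1.2\ell^3$ if $u<2$. By \eqref{kasner} and \eqref{mus}, at Kasner
points with these parameters $\mu_1\ge c\ell^{-6}\kappa$, while the eigenvalues
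of $K$ and their differences have modulus at least $c\ell^{-3}\kappa$.

In a quiet round, (a) and \eqref{approx} give
$|N|\le\kappa\exp(-\rho^{9/10}+CT)$, and $K$ changes by less than
$\kappa\exp(-\rho^{9/10})$. This gives the statements about such a round.

In a transition, $|N(s_1,x)|\ge\frac12\kappa\exp(-\rho^{9/10})$ by (a). Take a
solution of \eqref{model} in ${\cal B}$ which is within $C\kappa e^{-c\rho}$ of
$(K,N)$ at $s_1$. Its $N$ is not zero, so it is given by \eqref{taub}, with
$\omega\ge c\ell^{-3}\kappa$. The upper and lower bounds for $N(s_1,x)$ show
that $\omega|s_1-s_*|$ is comparable to $\rho^{9/10}$. If $c_1$ is small,
Gronwall's inequality shows that the two solutions stay within
$\kappa e^{-c\rho/2}$ of each other during the transition and during the step
preceding it.

The first round of a branch is quiet, and it will be seen in a moment that a
round which follows a transition is quiet. So the preceding step was quiet. If
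$s_*$ were less than $s_1$ then $|N|$ would have been larger at the beginning
of that step by a factor $\exp(cT\ell^{-3})$. This is impossible, because
$\rho^{9/10}$ changes by only $O(T\rho^{-1/10})$ in one step. Hence
\[
0<s_*-s_1\le C\rho^{9/10}\ell^3/\kappa .
\]
The bounce therefore takes place early in the transition, and at the end
$|N|\le\kappa\exp(-c\rho\ell^{-3})$. This shows that the next round is quiet
and proves the statements about $u$. The errors are summable, so that the bound
$u\le2\ell^3$ persists. On the solution \eqref{taub} the smallest eigenvalue of
$L$ is at least its final value, and where $|N|\le2\kappa/\rho$ the matrix $K$
is within $\kappa/\rho$ of one of its two limits. This proves the bound for
$\mu_1$ and (N4).

It also follows that a transition multiplies $\rho$ by a factor between
$1+cf(u)^{-2}$ and $2$. Hence at most $C\ell^7$ transitions occur before the
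clock reaches $\rho$. Each transition with $u<2$, except possibly the first, is
preceded by one whose final parameter is less than two, and that one multiplies
$\rho$ by at least $1+c$. This gives the last statement of the lemma.

Next consider (N3). Up to summable errors $\kappa$ is non-increasing, and it
loses at most a factor four in each transition. This gives the bounds for
$\kappa$. Each step advances the clock by at least $c\rho^{1/4}\ell^{-6}$, and
so
\begin{equation}\label{count}
\text{at most $C\rho^{3/4}\ell^6$ steps occur before the clock reaches $\rho$.}
\end{equation}
The steps for which the first alternative in (b) holds contribute at most
$C\rho^{3/4}\ell^7$ to $\log(1/r)$. By \eqref{taub} the others begin within a
time $C\rho^{1/3}\ell^3/\kappa$ of some $s_*$. They contribute at most
$C\rho^{1/3}\ell^3$ for each transition. The total is less than $\rho^{4/5}$.

To recover (N2), note that by (c) the Hermitian part of $L$ is at least
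$\frac12\mu_1$ on $P(Q')$, where $\mu_1$ is taken at the centre. For real $v$
with $|v|\le1$ we have $\chi\ge(1-w)\mu_1$, since $\kappa\ge\mu_1$. Hence
\[
|X|'\le-\tfrac12\mu_1|X|,\qquad|\Omega|'\le-\tfrac12(1-w)\mu_1|\Omega|
\]
on $P(Q')$. If $h$ is $|A|$ or $|B|$ on $P(Q')$, or $|\adj N|$ on $Q'$, then
$h'\le-\frac12\mu_1h+Ce^{-3\rho}/r'$. The last term is negligible compared with
$\mu_1e^{-2\rho}$. By the definition of the clock all the bounds in (N2) are
preserved.

By (N2), (N3) and \eqref{count}, on the part of a branch which follows a node
with clock $\rho$,
\begin{equation}\label{horizon}
\int\sup|X|\,ds\le e^{-2\rho},
\end{equation}
where the supremum is over the current polydisc. This is much smaller than the
side of the cube. Thus a curve of speed at most $2|X|$ which starts in $Q'$ and
runs towards the future stays in the polydiscs of the branch. By
\eqref{bianchi1} it then stays in the domain of Theorem \ref{thmdeparture}
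until it enters the region \eqref{linearphase}, and so it reaches $s=1$. Now
\eqref{eqz} gives $z>0$. The rest of (N1) follows from (c).
\end{proof}

Let $G$ be the set of points which belong to all cubes of an infinite branch.
Each generation of the tree is finite, so $G$ is compact. The errors in
Lemma \ref{rounds} are eventually amplified by the Kasner map. To estimate the
measure of $G$ they will be transported backwards, where they contract.

\begin{lemma}\label{measure}
The complement of $G$ in the union of the cubes $Q_*$ has measure at most
$C(\log\rho_0)^{-2}$. There is a function $u_*$ on $G$ such that
$|u_*^{-1}(I)|\le C|I|$ for all Borel sets $I$, and such that at the beginning
of any round preceded by exactly $i$ transitions
\begin{equation}\label{shadow}
|u(s,x)-f^i(u_*(x))|\le\exp(-\tfrac14\rho^{9/10}).
\end{equation}
\end{lemma}

\begin{proof}
The measure lost in Lemma \ref{step} is at most the integral over $x$ of the
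sum of $C\rho^{-2}$ over all nodes containing $x$. By \eqref{count} this is
$O(\rho_0^{-1})$. It remains to deal with \eqref{discard}.

Consider a node $(Q,s,\rho)$ at which a round is due to begin. Each previous
transition determines an inverse branch $u\mapsto u+1$ or $u\mapsto1+1/u$ of
$f$, which is the same for all points of $Q$. Let $\phi$ be their composition.
It is a M\"obius map with non-negative integer coefficients and determinant
$\pm1$. Thus $|\phi'|\le1$ and $|\phi''|\le2$ on $(1,\infty)$. Put
$U_Q(x)=\phi(u(s,x))$. If $Q^+$ is the final cube of the round then
Lemma \ref{rounds} gives
\begin{equation}\label{increment}
|U_{Q^+}-U_Q|\le\exp(-\tfrac13\rho^{9/10})\qquad\text{on }Q^+ .
\end{equation}
By (N1) and \eqref{roundstart}, $u(s,\cdot)$ is holomorphic and $O(\ell^3)$ on
$P(Q)$. So the second derivatives of both functions in \eqref{increment} are at
most $\exp(C\rho^{4/5})$. On a cube of side $r$ we have the interpolation
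inequality
\[
\sup|\nabla h|\le Cr^{-1}\sup|h|+C(\sup|h|\sup|\nabla^2h|)^{1/2}.
\]
It shows that $|\nabla(U_{Q^+}-U_Q)|\le\exp(-\frac17\rho^{9/10})$. The sum of
these bounds along a branch is small. Hence if, say, $\partial_1u_0\ge c_*>0$
on $Q_*$, then $\partial_1U_Q\ge c_*/2$ for all such nodes in $Q_*$.

On a discarded cube put $u_*=U_Q$, and on $G$ let $u_*$ be the limit of $U_Q$
along the branch. Summing \eqref{increment} gives
$|u_*-U_Q|\le\exp(-\frac14\rho^{9/10})$ wherever $u_*$ is defined in $Q$. The
same construction, started at a later round, gives \eqref{shadow}.

Let $x$ and $\tilde x$ be points of $Q_*$ where $u_*$ is defined, lying on a
line parallel to the first axis. We claim that
\begin{equation}\label{bilip}
|u_*(x)-u_*(\tilde x)|\ge\tfrac14c_*|x-\tilde x| .
\end{equation}
Take the last node at which a round is due to begin and whose cube $Q$ contains
both points. If there is none, use $Q_*$, $\rho_0$ and $u(s_0,\cdot)$ instead.
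If the node is discarded the claim is clear. Otherwise the points are separated
before the clock has doubled, and so $|x-\tilde x|\ge\exp(-4\rho^{4/5})$. This
is much larger than $|u_*-U_Q|$, and \eqref{bilip} follows from the bound for
$\partial_1U_Q$. Fubini's theorem now gives $|u_*^{-1}(I)|\le C|I|$, with the
discarded cubes included.

Suppose that $x$ is discarded after $i$ transitions with $u<2$. The fractional
part of $u$ at that node is the $i$th iterate of the fractional part of
$u_*(x)$ under the Gauss map $\xi\mapsto1/\xi$ mod $1$. It is within
$2\ell^{-3}$ of $0$ or $1$, and $\ell\ge\max(\log\rho_0,i/C)$. The Gauss map
preserves the measure $d\xi/(1+\xi)$, and $u_*$ is bounded. Hence $u_*(x)$ lies
in a fixed set of measure at most
\[
C\sum_{i\ge0}\max(\log\rho_0,i/C)^{-3}\le C(\log\rho_0)^{-2}.
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmapproach}]
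Lemma \ref{measure} gives the bounds for $|G|$ and $u_*-u_0$, as well as (iii).
The solutions on different branches agree where they overlap, by analytic
continuation in $s$. The argument following \eqref{horizon} shows that the
timelines over $G$ lie in the interior of the domain of dependence of the
initial hypersurface, and hence in the maximal development.

Put $\tau_0=\rho_0$. The bound for $\mu_1$ gives
$\rho\le\tau\le C\rho\ell^6$. Then (i) follows from (N2), (N3) and
\eqref{horizon}. Since $\alpha$ is proportional to $e^{-\tau}$ and
$\kappa\ge c\exp(-\tau^{4/5})$, the length $\int\alpha\kappa^{-1}d\tau$ is
finite.

Let the $\tau_i$ correspond to the times $s_*$ of the transitions. A transition
continues for at least $c\rho$ units of $\tau$ after its bounce, which gives
their separation. At the times considered in (ii), \eqref{taub} and
\eqref{shadow} show that $N/\kappa$ and the error in the exponents are at most
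$\exp(-c\tau^{1/2}\ell^{-3})$. By the Gauss, Codazzi and Einstein equations the
frame components of the curvature tensor, divided by $(\tr k)^2$, then have
their Kasner values up to an error of the same order. The Kasner value of the
Kretschmann scalar is $-16p_1p_2p_3(\tr k)^4$. Here $-p_1p_2p_3\ge c\ell^{-6}$
and $\tr k=\kappa/\alpha$. This proves (ii).

The fluid world lines are the integral curves of $\partial_s-v_aX_a$. By
\eqref{linearphase} the integral of $|\partial_i(v_aX_a^i)|$ up to the time
$c/\lambda$, in the original scaling, is at most
$C\lambda\int_1^{c/\lambda}s^{-\beta}ds$. This tends to zero with $\lambda$.
The integral over later times is small by \eqref{bianchi1}, (N2) and (N3). So
the Jacobian of the flow is as close to one as desired. Take the nodes of a
given generation whose cubes meet $G'$ and transport them along the flow to
$s=1$. The images are disjoint, since the displacement \eqref{horizon} is
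smaller than the gap which is created when two branches separate. Their union
therefore has measure at least $(1-\delta)|G'|$. The same holds for the set of
points which lie in infinitely many of these unions. By the same separation
property the world line through such a point follows a single branch, and so it
converges to a point of $G'$. The estimate for $k/\tr k$ follows from
\eqref{horizon} and Cauchy's inequality.

Finally, conservation of particle number and the bound for the Jacobian show
that $D=\sqrt{\det\gamma}\,\epsilon^{1/(1+w)}z^{-1/2}$ is bounded below on
these lines. Since
\[
\epsilon^{(1-w)/(1+w)}=(1+w)\frac{\alpha^2}{\det\gamma}\,\frac{D^2}{\Omega}
\]
and $\Omega\to0$, the energy density tends to infinity.
\end{proof}

\section{Asymptotics for a generic perturbation}\label{generic}

It remains to show that the bounces do not stop. Each Kasner equilibrium is
unstable, and so solutions which converge to one should lie on a stable
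manifold of positive codimension. The difficulty is to show that the unstable
direction, which is only seen in a minute region after many bounces, can be
reached by changing the original data.

\begin{theorem}\label{thmgeneric}
There is a meagre Borel set ${\cal Z}\subset{\cal D}$, null for every Gaussian
measure, with the following property. If $\lambda d\notin{\cal Z}$ in
Theorem \ref{thmapproach}, then the sequence of bounces is infinite for almost
every $x\in G$.
\end{theorem}

Consider one of the solutions of Theorem \ref{thmapproach} and a point
$x\in G$. In this section all polydiscs and Taylor series are centred at $x$.
The solution is obtained up to any finite time by finitely many applications of
Lemma \ref{ck}, each with room to spare. So up to that time it exists also for
nearby data and depends holomorphically on them. A perturbation of $(X,V)$ at a
given time is called \emph{compatible} if it is generated by a perturbation of
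the free fields, through the linearized constraints and definitions of $N$, $A$
and $B$. The linearization of \eqref{system} preserves compatibility in both
time directions. This is seen by differentiating a family of local analytic
solutions of the Einstein-Euler system and continuing analytically.

\begin{lemma}\label{runge}
Let $s_1>s_0$ and $0<r_1\le e^{-\rho(s_1)}$. Any compatible perturbation at
time $s_1$ which is holomorphic near the closed polydisc of radius $r_1$ is a
limit, in the norm $\|\cdot\|_{r_1}$, of linearized solutions whose data are
trigonometric polynomials.
\end{lemma}

\begin{proof}
At time $s$ the solution is holomorphic on a polydisc of radius $2R(s)$. Here
$R=\frac1{10}$ in the region \eqref{linearphase}, $R$ is a constant independent
of $\lambda$ from then until $s_0$, and after that $R$ is the side of the
current cube. The coefficients of the spatial derivatives in the linearized
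system have norm $\|\cdot\|_{R(s)}$ at most $h(s)=C(w)\sup|X|$. Put
$\varrho(s)=r_1+\int_s^{s_1}h$. Then $\varrho\le R/2$. This follows from the
smallness of $\eta_0$ in the first region, from \eqref{bianchi1} in the second
and from \eqref{horizon} in the third. By Lemma \ref{ck} the forward evolution
is bounded in the norms $\|\cdot\|_{\varrho(s)}$.

We prove the statement with $(s,\varrho(s))$ in place of $(s_1,r_1)$ for
$1\le s\le s_1$. For $s=1$ it follows by applying Runge's theorem, in the
variables $e^{ix^j}$, to the free fields. Suppose that it holds at $s$, and let
$\tilde s>s$ satisfy $2\int_s^{\tilde s}h<\frac12\min R$, where the minimum is
over $[1,s_1]$. By Taylor approximation it is enough to consider a perturbation
at $\tilde s$ whose free fields are polynomials. This has finite norm at the
radius $\varrho(\tilde s)+\frac12\min R$. Solve the linearized equations
backwards to $s$ by Lemma \ref{ck}. The result is compatible and is holomorphic
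on a polydisc of radius greater than $\varrho(s)$. Approximate it using the
hypothesis and evolve forwards. This proves the statement at $\tilde s$, and
$s_1$ is reached in finitely many stages.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgeneric}]
Suppose that there are only finitely many bounces at $x$. Then all late rounds
are quiet, $K(s,x)$ converges to a Kasner matrix $K_\infty$ with parameter
$f^i(u_*(x))$ for some $i$, and $\rho$ grows linearly in $s$. Both $N$ and
$K-K_\infty$ are integrable in $s$. By (iii), countably many values of $u_*(x)$
may be ignored. So it can be assumed that the numbers $\mu_1$, $\mu_2$, $\mu_3$
and $(1-w)\kappa$ belonging to $K_\infty$ are distinct.

It will first be shown that $v(s,x)$ converges. In the eigenframe of $K_\infty$
put $\pi_a=v_a^2$ and $g_a=1$ for $a\le3$. Put $\pi_4=z$, $g_4=1/(1-w)$ and
$\mu_4=\kappa$. Then $\chi$, computed using $K_\infty$, is
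$\sum\pi_i\mu_i/\sum\pi_ig_i$. Up to integrable errors \eqref{eqv} gives
\[
\pi_i'=2(g_i\chi-\mu_i)\pi_i,\qquad
\chi'=-2\,\frac{\sum\pi_i(\mu_i-g_i\chi)^2}{\sum\pi_ig_i}.
\]
Since $\chi$ is bounded, the last numerator is integrable. It is uniformly
continuous and so tends to zero. The ratios $\mu_i/g_i$ are distinct, and hence
at any limit point of $v$ only one $\pi_i$ is non-zero. The limit set is
therefore finite, and being connected it is a point $v_\infty$. By (N1) and
(N2), $(K,N,A,B,\Omega,v,{\rm Im}\,q)$ converges to
$(K_\infty,0,0,0,0,v_\infty,0)$ uniformly on the polydiscs of the branch.

Next consider any Kasner matrix $K_*$ with $1<u<\infty$ and any real $v_*$ with
$|v_*|\le1$. Use an eigenframe of $K_*$ in which its negative eigenvalue $k_1$
comes first, and put $b=\frac13\mu_1(K_*)$. Given $\theta>0$, $s_1$ and $r_1$,
write $t=s-s_1$ and $r(s)=r_1e^{-bt}$. Say that a solution is \emph{trapped} at
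$x$ if for all $s\ge s_1$ it is holomorphic on the polydisc of radius $4r(s)$
and satisfies there
\begin{equation}\label{trapped}
|K-K_*|,\ |N|,\ |A|,\ |B|,\ |\Omega|,\ |v-v_*|,\ |{\rm Im}\,q|\le\theta,\qquad
|X|\le\theta r(s)e^{-bt}.
\end{equation}
In the rest of the proof constants depend only on $w$, $K_*$ and $v_*$, and
$\theta$ is small in terms of them.

Let $Z$ be the difference of the values of $(K,N,A,B,E,j,X/r)$ for two trapped
solutions. The stress $S$ is a homogeneous function of $(E,j)$ of degree one.
On the segment joining the two values its derivative is within $O(\theta)$ of
the constant value determined by $v_*$. Hence \eqref{eqX}--\eqref{eqj} and
Cauchy's inequality give
\begin{equation}\label{difference}
Z'=(M+O(\theta))Z+O(\theta re^{-bt})\partial Z
\end{equation}
on the polydisc of radius $2r$, with holomorphic coefficients. The constant
matrix $M$ is block triangular. Its eigenvalues are zero for $K$ and negative
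for $A$, $B$, $j$, $X/r$ and all entries of $N$ except $N_{11}$. The entry
$N_{11}$ is a left eigenvector with eigenvalue $-2k_1>0$. The remaining
eigenvalue $m_E$ belongs to $E$, and if it is positive it has a left
eigenvector of the form $E+\xi\cdot j$. Thus the largest eigenvalue
$m=\max(-2k_1,m_E)$ is positive and semisimple. Let $\Pi$ be its spectral
projection.

Lemma \ref{ck} gives $\|Z(s)\|_{r(s)}\le Ce^{(m+C\theta)t}\|Z(s_1)\|_{r_1}$. At
the point $x$, therefore, \eqref{difference} is an ODE with a forcing term
bounded by $C\theta e^{(m-b/2)t}\|Z(s_1)\|_{r_1}$. Its solution $Z(s,x)$ is
bounded, by \eqref{trapped}. Now use the argument of Lyapunov and Perron.
Choose $\tilde m<m$ greater than zero, $m-b/2$ and the other eigenvalues, and
let $\zeta=\sup e^{-\tilde mt}|Z(s,x)|$. Integrating the equation for $\Pi Z$
from infinity and that for $(I-\Pi)Z$ from $s_1$ gives
\[
\sup e^{-\tilde mt}|\Pi Z(s,x)|\le C\theta(\zeta+\|Z(s_1)\|_{r_1}),\qquad
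\zeta\le C\|Z(s_1)\|_{r_1}+C\theta\zeta .
\]
It follows that any two trapped solutions satisfy
\begin{equation}\label{cone}
|\Pi Z(s_1,x)|\le C_2\theta\|Z(s_1)\|_{r_1}.
\end{equation}

Return to the given solution and suppose that $(K_\infty,v_\infty)$ is within
$\theta/2$ of $(K_*,v_*)$. For large $s_1$ choose a rational $r_1$ with
$2|X(s_1,x)|\le\theta r_1\le3|X(s_1,x)|$. By (N2), (N3) and Cauchy's
inequality, $|X|\le\theta r_1$ on the polydisc of radius $4r_1$. After that
$|X|$ decays at a rate at least $2b$. Since $\rho'\le b$, the polydiscs of
radius $4r(s)$ lie well inside those of the branch. Hence the solution is
trapped.

There are arbitrarily large rational $s_1$ such that
$\max(|X_2|,|X_3|)>c|X|$ at $(s_1,x)$. Otherwise $|X|$ would eventually decay
at a rate close to the largest eigenvalue of $L$. But $\det X$ decays at the
rate $\tr L$, which would contradict $|\det X|\le|X|^3$. Take such a time and
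suppose for definiteness that $|X_3|>c|X|$.

We claim that there is a real compatible perturbation $\dot Z$ at time $s_1$
with
\begin{equation}\label{test}
\|\dot Z\|_{r_1}\le C,\qquad|\Pi\dot Z(x)|\ge c .
\end{equation}
If $m=-2k_1$, let $\psi$ be the affine function with $\psi(x)=0$,
$X_3\psi=1$ at $x$ and $|\nabla\psi|=1/|X_3(x)|$. Put $\dot X_2=\psi X_1$ and
leave the other free fields unchanged. The variation of $[X_2,X_3]$ is
$\psi[X_1,X_3]-(X_3\psi)X_1$, and so $\dot N_{11}(x)=-1$. On the polydisc of
radius $4r_1$ we have $|\psi|\le C/\theta$, $|X_a\psi|\le C$ and
$|\dot X|\le Cr_1$. The variations of $N$, $A$ and $B$ are linear in $X_a\psi$
and $\psi(N,A,B)$. They are bounded by $C$ if $s_1$ is large, because
$(N,A,B)\to0$. The constraints and Cauchy's inequality then bound $\dot E$ and
$\dot j$ on the polydisc of radius $2r_1$. If instead $m=m_E>-2k_1$, put
$\dot K=I$ and leave the other free fields unchanged. The constraints give
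$\dot E=2\kappa$ and $\dot j=O(\theta)$. In both cases \eqref{test} follows
from the description of the left eigenvectors.

Fix $\theta=\theta(K_*,v_*)$ so small that \eqref{test} contradicts
\eqref{cone}. By Lemma \ref{runge}, after taking real parts, there is a
trigonometric polynomial $\dot d\in{\cal D}$ with rational coefficients whose
linearized solution satisfies
\begin{equation}\label{escape}
|\Pi\dot Z(s_1,x)|>C_2\theta\|\dot Z(s_1)\|_{r_1}.
\end{equation}
This inequality, and the holomorphic dependence on the data up to time $s_1$ on
the polydisc of radius $5r_1$, persist on an open neighbourhood ${\cal O}$ of
$(\lambda d,x)$ in ${\cal D}\times T^3$. Let ${\cal C}$ be the set of pairs in
${\cal O}$ for which the solution is trapped. By Montel's theorem it is closed
in ${\cal O}$. If $(\tilde d,\tilde x)\in{\cal C}$, then \eqref{cone} and
\eqref{escape} show that $(\tilde d+h\dot d,\tilde x)\notin{\cal C}$ for all
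small $h\ne0$. So for each $\tilde x$ the section of ${\cal C}$ meets every
line parallel to $\dot d$ in a countable set, and it is null for every Gaussian
measure. By Fubini's theorem the set of data whose section of ${\cal C}$ has
positive measure in $T^3$ is null. It is also a countable union of closed sets,
because ${\cal C}$ is one and the measure of the sections of a closed set is
upper semicontinuous. Since Gaussian measures have full support it is meagre.

Countably many sets ${\cal C}$ suffice to contain all the pairs
$(\lambda d,x)$ under consideration. Indeed the factor $\lambda^{-1}$ used in
the rescaling can be replaced here by a nearby rational number. The possible
limits $(K_\infty,v_\infty)$ are covered by countably many of the balls of
radius $\theta(K_*,v_*)/2$. The parameters $s_1$, $r_1$ and $\dot d$ are
rational, and ${\cal O}$ can be taken from a countable base. Let ${\cal Z}$ be
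the union of the corresponding exceptional sets of data.
\end{proof}

If $d$ has a Gaussian distribution then it is almost surely non-degenerate, and
$\lambda d$ has a Gaussian distribution for each $\lambda>0$. Moreover the
partial quotients of almost every real number obey the Gauss-Kuzmin law. Using
Fubini's theorem and (iii), the results of this paper can thus be combined as
follows.

\begin{theorem}\label{thmmain}
Let $0\le w<1$ and fix a Gaussian measure on ${\cal D}$. For almost every $d$
and every $\delta>0$ there is $\lambda_0>0$ such that the following holds for
almost every $\lambda\in(0,\lambda_0)$. The solution of the Einstein-Euler
system with data $\lambda d$ satisfies (i)--(iv) of Theorem \ref{thmapproach}
on a set of timelines of measure greater than $1-\delta$, and each of these
timelines has infinitely many bounces. Its Kasner epochs follow the full orbit
of $u_*(x)$ under the Kasner map. The number of epochs between successive
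inversions takes the value $i$ with frequency $\log_2(1+1/(i(i+2)))$. The
starting value $u_*(x)$ is within $\delta$ of the parameter $u_0(x)$ determined
by the linearized solution.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{allen} P. T. Allen and A. D. Rendall, Asymptotics of linearized
cosmological perturbations. J. Hyperbolic Differ. Equ. 7 (2010), 255--277.

\bibitem{andersson} L. Andersson and A. D. Rendall, Quiescent cosmological
singularities. Commun. Math. Phys. 218 (2001), 479--511.

\bibitem{anguige} K. Anguige and K. P. Tod, Isotropic cosmological
singularities I. Polytropic perfect fluid spacetimes. Ann. Phys. 276 (1999),
257--293.

\bibitem{beguin} F. B\'eguin and T. Dutilleul, Chaotic dynamics of spatially
homogeneous spacetimes. Commun. Math. Phys. 399 (2023), 737--927.

\bibitem{bkl70} V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz,
Oscillatory approach to a singular point in the relativistic cosmology.
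Adv. Phys. 19 (1970), 525--573.

\bibitem{bkl82} V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz, A
general solution of the Einstein equations with a time singularity.
Adv. Phys. 31 (1982), 639--667.

\bibitem{benedicks} M. Benedicks and L. Carleson, On iterations of $1-ax^2$ on
$(-1,1)$. Ann. Math. 122 (1985), 1--25.

\bibitem{beyer} F. Beyer, The extremely-tilted fluid regime near asymptotically
Kasner big bang singularities. arXiv:2602.19361.

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, Real algebraic geometry.
Springer, Berlin, 1998.

\bibitem{brehm} B. Brehm, Bianchi VIII and IX vacuum cosmologies: almost every
solution forms particle horizons and converges to the Mixmaster attractor.
arXiv:1606.08058.

\bibitem{luk} G. Fournodavlos and J. Luk, Asymptotically Kasner-like
singularities. Amer. J. Math. 145 (2023), 1183--1272.

\bibitem{frs} G. Fournodavlos, I. Rodnianski and J. Speck, Stable big bang
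formation for Einstein's equations: the complete sub-critical regime.
J. Amer. Math. Soc. 36 (2023), 827--916.

\bibitem{jacobs} K. C. Jacobs, Spatially homogeneous and Euclidean cosmological
models with shear. Astrophys. J. 153 (1968), 661--678.

\bibitem{li} W. Li, BKL bounces outside homogeneity: Gowdy symmetric
spacetimes. arXiv:2408.12427.

\bibitem{liebscher} S. Liebscher, J. H\"arterich, K. Webster and M. Georgi,
Ancient dynamics in Bianchi models: approach to periodic cycles.
Commun. Math. Phys. 305 (2011), 59--83.

\bibitem{reiterer} M. Reiterer and E. Trubowitz, The BKL conjectures for
spatially homogeneous spacetimes. arXiv:1005.4908.

\bibitem{weaver} A. D. Rendall and M. Weaver, Manufacture of Gowdy spacetimes
with spikes. Class. Quantum Grav. 18 (2001), 2959--2975.

\bibitem{ringstrom} H. Ringstr\"om, The Bianchi IX attractor.
Ann. Henri Poincar\'e 2 (2001), 405--500.

\bibitem{rs} I. Rodnianski and J. Speck, Stable big bang formation in near-FLRW
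solutions to the Einstein-scalar field and Einstein-stiff fluid systems.
Selecta Math. 24 (2018), 4293--4459.

\bibitem{uggla} C. Uggla, H. van Elst, J. Wainwright and G. F. R. Ellis, The
past attractor in inhomogeneous cosmology. Phys. Rev. D 68 (2003), 103502.

\bibitem{fluids} Mixmaster fluids near the big bang. Preprint,
arXiv:2512.11375.

\bibitem{counting} Counting BKL bounces in vacuum Gowdy spacetimes. Preprint,
arXiv:2612.34109.

\bibitem{proof} Proof of the Belinski-Khalatnikov-Lifshitz conjecture.
Preprint, arXiv:2612.51146.

\end{thebibliography}

\end{document}
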